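\documentclass[10pt,reqno]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Def}[Thm]{Definition}
\newtheorem*{MainThm}{Main Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\ox}{\otimes}
\newcommand{\half}{\tfrac12}
\newcommand{\til}[1]{\widetilde{#1}}
\DeclareMathOperator{\Red}{Red}
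\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Li}{Li_2}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\begin{document}
\title{Invariants of Hyperbolic 3-Manifolds from Split Real Quantum Groups:\\ The Volume Conjecture in All Types}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A convergent state integral model is constructed for every simple Lie algebra $\g$. Its building block is the flip operator, four copies of which make up the braiding of the positive representations of $\cU_{q\til q}(\g_\R)$. We show that the flip continues analytically to a Schwartz vector with the symmetry of a tetrahedron, satisfying the 2--3 identity. This gives an invariant of every cusped hyperbolic 3-manifold, and in particular of every hyperbolic link. We prove the volume conjecture for these invariants, for all such manifolds and all $\g$: the rate of decay is the hyperbolic volume multiplied by the Dynkin index of the principal $\fsl_2\subset\g$.
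\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

In this paper we attach invariants of cusped hyperbolic 3-manifolds to the split real quantum group $\cU_{q\til q}(\g_\R)$ of an arbitrary simple Lie algebra $\g$, and we prove the volume conjecture for them. The construction extends to all Lie types the $\fsl_2$ state integrals of Hikami \cite{Hi}, Dimofte \cite{Di1} and Andersen--Kashaev \cite{AK}.

The \emph{positive representations} $\cP_\lambda$ of $\cU_{q\til q}(\g_\R)$, where $q=e^{\pi\bi b^2}$, were defined by Frenkel and Ip \cite{FI,Ip1,Ip2}. They are labelled by points $\lambda$ of the real Cartan subalgebra $\fh$. In \cite{Ip3}, Ip constructed their universal $R$ operator and a ribbon element, and suggested that these should lead to a new class of topological invariants. The obstacle is that $R$ is a unitary operator on an infinite dimensional space, so the traces in the Reshetikhin--Turaev construction do not converge.

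For $\fsl_2$ there is a way around this. The braiding is a composition of four \emph{flips} of quantum Teichm\"uller theory \cite{Ka}, and a flip is a flat tetrahedron. Giving the tetrahedron positive dihedral angles makes the integrals converge. This is the Teichm\"uller TQFT of \cite{AK}, whose knot invariant was conjectured there to decay like $\exp(-\Vol/2\pi b^2)$. The conjecture was proved for twist knots in \cite{BGP}, and for geometric triangulations satisfying a combinatorial condition in \cite{BW}. Invariants of Turaev--Viro type for $\cU_{q\til q}(\fsl(2,\R))$ are studied in \cite{LMSWY}.

In higher rank the braiding is still a composition of four flips, by work of Schrader--Shapiro \cite{SS}, Ip \cite{Ip4} and Goncharov--Shen \cite{GS}. In type $A$, Dimofte, Gabella and Goncharov \cite{DGG} cut a tetrahedron into octahedra, each of which behaves like an $\fsl_2$ tetrahedron, and proposed the resulting partition functions; see also \cite{Di2}. To our knowledge, no state integral model has been constructed outside type $A$, and no general volume theorem has been proved in rank at least two.

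Normalize the invariant form on $\fh$ so that long roots have square length $2$. Let $\rho^\vee$ be the half sum of the positive coroots, and put
\begin{equation}D=2(\rho^\vee,\rho^\vee).\end{equation}
This is the Dynkin index of the principal $\fsl_2$. It equals $m(m^2-1)/6$ for $\fsl_m$, $28$ for $G_2$, and $1240$ for $E_8$. An \emph{angle structure} on a tetrahedron assigns nonnegative angles to its edges, equal on opposite edges and with sum $\pi$ at each vertex. It is \emph{positive} if no angle vanishes, and \emph{flat} if some angle equals $\pi$.

\begin{MainThm}
Let $\g$ be any simple Lie algebra.
\begin{enumerate}
\item For $b>0$, the flip operators attached to the three flat angle structures of an oriented tetrahedron $\Delta$ are, up to phase, boundary values of a single analytic family $\Psi_\Delta(\theta)$. For positive $\theta$ these are Schwartz vectors. They require no ordering of the vertices, and they satisfy the 2--3 identity.
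\item Gluing them gives, for every oriented cusped hyperbolic 3-manifold $M$ of finite volume, a topological invariant $Z_b(M)$. It is a Schwartz vector, defined up to phase, in the Heisenberg representation of $H^1(\partial M;\fh)$.
\item As $b\to0$, the vectors $e^{D\Vol(M)/2\pi b^2}Z_b(M)$, multiplied by suitable phases, converge in the Schwartz topology to a nonzero Gaussian.
\end{enumerate}
In particular, an oriented hyperbolic link $L\subset S^3$ with $k$ components has an invariant $J_b(L;\lambda_1,\dots,\lambda_k)$, a Schwartz function on $\fh^k$ defined up to a constant phase, and for every $\lambda\in\fh^k$
\begin{equation}\label{VC}
\lim_{b\to0}2\pi b^2\log|J_b(L;\lambda)|=-D\Vol(S^3\setminus L).
\end{equation}
\end{MainThm}

The first difficulty is that a flip is a long product of quantum dilogarithms ($1800$ of them in type $E_8$, for words that are powers of a Coxeter element), while a tetrahedron has only two independent angles. We arrange the factors on a rectangular grid. The tetrahedral symmetry then becomes a telescoping sum, provided that the angles enter in the direction $\rho^\vee+b^2\rho$. Convergence follows because this vector is positive on all positive coroots.

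The main difficulty is the asymptotics. The usual saddle point argument needs every dilogarithm to have its shape parameter in the upper half plane. In general these parameters are complicated rational functions of the shape $x$ of $\Delta$, and we control them only near $x=0$. We use instead that the whole tetrahedron, suitably normalized, is a holomorphic function of $x$. Unitarity of the three flips bounds this function near the real axis. The maximum principle then carries the asymptotics from a small disc to the entire upper half plane, and the 2--3 identity shows that the leading term never vanishes. The result is the following (cf.\ Theorem \ref{tetasym}).

\begin{Thm}
Let $\Delta$ be any ideal hyperbolic tetrahedron, with dihedral angles $\theta$. Up to a phase and a real Heisenberg translation, $e^{D\Vol(\Delta)/2\pi b^2}\Psi_\Delta(\theta)$ converges to a nonzero Gaussian as $b\to0$.
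\end{Thm}

We rely on the cluster structure of \cite{GS} and the cluster quantization of \cite{FG2}. Gluing by symplectic reduction, with convergence controlled by polytopes of angles, is the point of view of \cite{Di1,Di2}. The linear algebra of Proposition \ref{NZ} is due to Neumann--Zagier \cite{NZ} for $\fsl_2$, and to \cite{BFG,GZ,Gu} in type $A$. The use of regular triangulations of the Epstein--Penner cells follows the treatment of the 3D index in \cite{GHRS}.

Two limitations should be stated. Every ideal triangulation with a positive angle structure has a partition function, unchanged by 2--3 moves that respect the angles, but we do not prove that all such triangulations give $Z_b(M)$. Also, $J_b$ is built from the factors of $R$ by means of a decomposition of the link complement, and we do not prove a formula for it in terms of a link diagram.

Here is the plan. Section \ref{sec:prelim} collects what we need about the quantum dilogarithm, Heisenberg representations and cluster coordinates. Section \ref{sec:glue} sets up the gluing. Sections \ref{sec:tet}, \ref{sec:inv} and \ref{sec:vol} prove parts (1), (2) and (3) of the Main Theorem respectively.

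\section{Preliminaries}\label{sec:prelim}

We write $\bi=\sqrt{-1}$ and $Q=b+b^{-1}$, where $b>0$. The sign $\doteq$ means equality up to a constant of modulus one.

Let $n=\dim\fh$ and $N=l(w_0)$, and identify $\fh$ with its dual. We denote the simple roots by $\alpha_i$ and the fundamental weights by $\varpi_i$. Put $d_i=\half(\alpha_i,\alpha_i)$, $\alpha_i^\vee=\alpha_i/d_i$, $b_i=b\sqrt{d_i}$ and $\mu^*=-w_0\mu$. With $\rho=\sum\varpi_i$, define
\begin{equation}
\rho_b=\rho^\vee+b^2\rho,\qquad D_b=2(\rho_b,\rho_b).
\end{equation}
Thus $\rho_b^*=\rho_b$ and $(\rho_b,\alpha_i)=1+b_i^2$.

\subsection{The quantum dilogarithm}

For $|\im z|<Q/2$ let
\[
\Phi_b(z)=g_b(e^{2\pi bz})=\exp\int_{\R+\bi0}\frac{e^{-2\bi zt}}{4\sinh(bt)\sinh(t/b)}\frac{dt}{t}.
\]
This function has modulus one on $\R$, and tends to $1$ as $\re z\to-\infty$, uniformly in closed substrips. It satisfies $\Phi_b(z)\Phi_b(-z)\doteq e^{\pi\bi z^2}$. In terms of the function $G_b$ of \cite{BT,Ip3}, we have the Fourier transforms
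\begin{equation}\label{FT}
\Phi_b(z)=\int_{\R+\bi0}\frac{e^{-\pi\bi t^2}e^{2\pi\bi zt}}{G_b(Q+\bi t)}dt,\qquad
\Phi_b(z)^{-1}=\int_{\R+\bi0}\frac{e^{-\pi Qt}e^{2\pi\bi zt}}{G_b(Q+\bi t)}dt .
\end{equation}
On a strip $|\im x|\le\pi-\delta$, for $0<b\le1$,
\begin{equation}\label{semi}
\log\Phi_b\Big(\frac{x}{2\pi b}\Big)=\frac{\Li(-e^x)}{2\pi\bi b^2}+b^2\varepsilon_b(x),
\end{equation}
where $\varepsilon_b$ is uniformly bounded and has an asymptotic expansion in powers of $b$ in the space of bounded holomorphic functions on the strip. This follows by replacing $t$ with $bt$ in the integral and applying Taylor's formula to $b^2t/\sinh(b^2t)$; cf.\ \cite{AK,BGP}. In particular, the $k$-th derivative of $\Phi_b$ on $\R$ is $O((b^{-1}+|z|)^k)$ for $b\le 1$. Since $\Phi_b=\Phi_{1/b}$, multiplication by $\Phi_b^{\pm1}$ preserves Schwartz functions for every $b$.

\subsection{Heisenberg representations}

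For a real symplectic space $(V,\omega)$, let $\cH(V)$ be the irreducible unitary representation of
\begin{equation}\label{weyl}
W(u)W(v)=e^{\pi\bi\omega(u,v)}W(u+v),\qquad W(u)=e^{2\pi\bi\hat u}.
\end{equation}
A Schr\"odinger model $\cH(V)=L^2(\R^m)$ gives the spaces $\cS(V)\subset\cS'(V)$ of Schwartz and tempered vectors. A \emph{Gaussian} is a function $ce^{-y\cdot Ay+l\cdot y}$ with $c\ne0$ and $\re A>0$; it is \emph{centered} if $l=0$. These notions do not depend on the model. We fix a harmonic oscillator and denote its Sobolev norms by $\|\cdot\|_k$, $k\in\Z$. For real $v$, the operator $W(v)$ has norm $O((1+|v|)^{|k|})$ with respect to $\|\cdot\|_k$.

For $v\in V_\C$, the operator $W(v)$ acts on the span of the Gaussians. Hence it acts on the algebraic antidual of this span, which contains $\cS'(V)$, and \eqref{weyl} still holds. Let $w\in V$, and take a model in which $\hat w$ is a multiple of a coordinate. For tempered $\psi,\psi'$, the equation $\psi'=W(\bi w)\psi$ says that $\psi'=e^{-2\pi\hat w}\psi$ as distributions. It suffices to test it on the real translates $W(v)\gamma$ of one Gaussian $\gamma$, as one sees by taking the Fourier transform of $\bar\gamma\psi'-\bar\gamma e^{-2\pi\hat w}\psi$.

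\begin{Lem}\label{tube}
For $\psi\in\cS'(V)$ let $\cK(\psi)=\{w\in V: W(\bi w)\psi\in\cS'(V)\}$.
\begin{enumerate}
\item[(a)] $\cK(\psi)$ is convex. If $w$ lies between $w',w''\in\cK(\psi)$, then
\[\|W(\bi w)\psi\|_{-k}\le C_k(1+|w'-w''|)^k\big(\|W(\bi w')\psi\|_{-k}+\|W(\bi w'')\psi\|_{-k}\big).\]
\item[(b)] For $\im v$ in the interior of $\cK(\psi)$, the map $v\mapsto W(v)\psi$ is holomorphic with values in $\cS(V)$.
\item[(c)] If $w\in\cK(\psi)$, $\omega(w,e)=0$, and all derivatives of $f$ grow at most polynomially, then $W(\bi w)f(\hat e)\psi=f(\hat e)W(\bi w)\psi$.
\end{enumerate}
\end{Lem}
\begin{proof}
(a) We may assume $w'=0$. After a rotation preserving the oscillator, $W(\bi w'')$ is multiplication by $e^{ay_1}$. For $0\le s\le1$ we have
\[e^{say_1}\psi=\frac{e^{say_1}}{1+e^{ay_1}}\,(\psi+e^{ay_1}\psi),\]
and the $j$-th derivative of the fraction is $O(|a|^j)$.

(b) We may assume that $0$ is the interior point in question. By (a), the vectors $W(\bi w)\psi$ with $w$ small are bounded in one norm $\|\cdot\|_{-k}$. The functions $y^m/\cosh(\epsilon y)$ have bounded derivatives, so $\|\hat u^m\psi\|_{-k}<\infty$ for all $u$ and $m$. The $\hat u^m$ span the Weyl algebra. Hence $\psi\in\cS(V)$, with locally uniform bounds. A locally bounded map whose pairings with Gaussians are holomorphic is holomorphic.

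(c) Use a model in which $\hat w$ and $\hat e$ are both multiplication operators.
\end{proof}

Let $C\subset V$ be an isotropic subspace with a Haar measure. In a model $L^2(C\times\R^m)$ where $C$ acts by translations, integration over $C$ is a continuous map
\[\Red:\cS(V)\to\cS(C^\perp/C),\]
called \emph{reduction}. It takes (centered) Gaussians to (centered) Gaussians. Up to phase, it is the only continuous map with
\begin{equation}\label{red}
\Red W(v)=W(v)\Red\quad(v\in C^\perp),\qquad \|\Red\psi\|^2=\int_C\langle W(c)\psi,\psi\rangle\,dc.
\end{equation}
By Fubini's theorem, reduction can be carried out in stages.

\subsection{Cluster coordinates}

We recall the coordinates of \cite{GS}; see also \cite{IOS}. Let $G$ be the simply connected group of $\g$. A decorated flag is a point of the quotient of $G$ by a maximal unipotent subgroup. A generic pair of decorated flags has an invariant in the Cartan subgroup. Let $h(A,B)\in\fh$ be the logarithm of its modulus, so that $h(B,A)=h(A,B)^*$.

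A \emph{marking} of a triangle $f=ABC$ consists of an apex $A$ and a reduced word $(i_1,\dots,i_N)$ of $w_0$, read from $B$ to $C$. The reversed word read from $C$ to $B$ is the same marking. A marking determines a chain of decorated flags $B=B_0,\dots,B_N=C$. The data $h_k=h(B_k,A)$ and $c=h(B,C)$ lie in
\[
U_f=\{(h_0,\dots,h_N,c)\in\fh^{N+2}: h_k-h_{k-1}=\tau_k\alpha_{i_k},\ \tau_k\in\R\}.
\]
The distinct functions among $(\varpi_i,h_k)$ and $(\varpi_i,c)$ are the logarithms of the moduli of the $N+2n$ cluster variables. To a variable of node $i$ we attach the basis vector $e$ on which it takes the value $d_i$ while the others vanish. These vectors define a lattice and a Haar measure.

The \emph{edge values} of $u\in U_f$ are $u_{BA}=h_0$, $u_{CA}=h_N$ and $u_{BC}=c$, with $u_{wv}=u_{vw}^*$. The remaining $N-n$ variables are \emph{interior}.

Put $\beta_k=s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}$. Let $c_k=(\varpi_j,c)$ if $\beta_k=\alpha_j$, and $c_k=0$ if $\beta_k$ is not simple, so that $c=\sum c_k\beta_k^\vee$. The logarithms of the Lusztig parameters are
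\[p_k=c_k-\half(\alpha_{i_k},h_{k-1}+h_k).\]
We have $h_k=s_{i_k}h_{k-1}+(c_k-p_k)\alpha_{i_k}^\vee$. Hence $(h_0,c,p_1,\dots,p_N)$ are coordinates on $U_f$, and
\begin{equation}\label{psum}
s_{i_1}\cdots s_{i_k}h_k=h_0-\sum_{l\le k}(c_l-p_l)\beta_l^\vee,\qquad \sum_kp_k\beta_k^\vee=c-h_0-h_N^*.
\end{equation}
For the orientation $(A,B,C)$, the quiver of \cite{GS} is the skew form
\begin{equation}\label{form}
\omega_f=\half\sum_k\tau_k\wedge(p_k+c_k)+\half\sum_{k<l}(\beta_k^\vee,\beta_l^\vee)\,c_l\wedge c_k ,
\end{equation}
where $(\phi\wedge\psi)(a,u)=\phi(a)\psi(u)-\phi(u)\psi(a)$. The first sum is the amalgamation of the elementary quivers, and the second gives the half arrows along the base. The opposite orientation has the opposite form.

Rescaling the decoration at a vertex $v$ by $e^\mu$ translates $U_f$ by a vector $\kappa_v(\mu)$:
\[
\kappa_A(\mu):\ h_k=\mu^*,\ c=0;\qquad \kappa_B(\mu):\ p_k=0,\ h_0=c=\mu;\qquad \kappa_C(\mu):\ p_k=0,\ h_0=0,\ c=\mu^*.
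\]
For a complex $X$ whose 2-cells are marked triangles, let $U_X$ be the space of collections $(u_f)$ whose edge values agree. It contains vectors $\kappa_v(\mu)$ for the vertices $v$ of $X$. If $X$ is an oriented surface, we give $U_X$ the form $\omega=\sum\omega_f$.

\begin{Lem}\label{kappa}
(a) The map $\kappa:\fh^3\to U_f$ is injective, and its image is the orthogonal of the interior basis vectors. If $v^-,v,v^+$ are the vertices in cyclic order, then
\begin{equation}\label{kap}
\omega_f(\kappa_v(\mu),u)=\half(\mu,u_{vv^-}-u_{vv^+}).
\end{equation}
(b) For a triangulated sphere $\Sigma$ with $F$ triangles, the kernel of $\omega$ is spanned by the $\kappa_v(\mu)$. The symplectic space $V_\Sigma=U_\Sigma/\ker\omega$ has dimension $NF-2n$.

\noindent(c) For a triangulated polygon, the space $U^0$ of vectors with zero values on the sides meets $\ker\omega$ trivially.
\end{Lem}
\begin{proof}
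(a) The $p_k$ recover the parameter at $A$, and the edge values then recover the other two. By summation by parts, the first sum in \eqref{form} takes on $(a,u)$ the value
\[
-\sum_k p_k(a)\tau_k(u)+\sum_k\tau_k(a)c_k(u)+\half(h_0(a),h_0(u))-\half(h_N(a),h_N(u)).
\]
So $a$ is orthogonal to the interior vectors exactly when $p_k(a)$ depends only on $i_k$. This describes the image of $\kappa$. The same formula gives \eqref{kap} for $v=A$. For $a=\kappa_B(\mu)$, equation \eqref{psum} gives $h_N(a)=0$ and
\[\tau_k(a)=-\half(\beta_k^\vee,\beta_k^\vee)c_k(a)-\sum_{l>k}(\beta_k^\vee,\beta_l^\vee)c_l(a).\]
Hence $\sum\tau_k(a)c_k(u)$ and the second sum in \eqref{form} add up to $-\half(\mu,c(u))$, which proves \eqref{kap} for $B$. For $C$, reverse the word.

(b), (c) Suppose that $a$ is orthogonal to all basis vectors not on the boundary. Then $a_f=\sum_v\kappa_v(\mu_{f,v})$. Let $f,f'$ share the edge $vw$. The agreement of edge values says that $\mu_{f,v}+\mu_{f,w}^*$ is the same for $f$ and $f'$. By \eqref{kap}, orthogonality to the vectors of this edge says the same of $\mu_{f,v}-\mu_{f,w}^*$. So $\mu_{f,v}$ does not depend on $f$. The converse follows from \eqref{kap}, and Euler's formula completes (b). For an $m$-gon we find that $(U^0)^\perp$ has dimension $mn$, which is the codimension of $U^0$. This proves (c).
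\end{proof}

\subsection{Mutations and intertwiners}\label{sec:mut}

Consider the mutation at a variable $A$ with basis vector $e$ and multiplier $d$. Its exchange relation is $AA'=M_++M_-$, where $\log(M_+/M_-)=\omega(a,e)$ at the point with logarithmic coordinates $a$. Replacing the relation by $AA'=M_\mp$ defines a linear map $m_\pm$. Both maps preserve the forms, the lattices and the vectors $\kappa_v(\mu)$. The mutation itself is
\begin{equation}\label{mutcl}
a\longmapsto m_+\big(a-d^{-1}\log(1+e^{\omega(a,e)})\,e\big).
\end{equation}
On a sphere $\Sigma$, its \emph{intertwiner} is the unitary operator
\begin{equation}\label{mutq}
m_+\circ\Phi_{b\sqrt d}(\hat e/\sqrt d)\ \doteq\ m_-\circ\Phi_{b\sqrt d}(-\hat e/\sqrt d)^{-1},
\end{equation}
where $m_\pm$ also denote the induced maps of Heisenberg representations. It preserves $\cS$ and $\cS'$. We use the following known results.

\begin{Thm}\label{known}
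(a) \cite{GS} The seeds attached to any two marked triangulations of a polygon are related by mutations at variables not on its sides.

\noindent(b) \cite{FG2,GS}, cf.\ \cite{KN}. Two sequences of mutations between the same two seeds have the same intertwiner, up to phase.
\end{Thm}

When the underlying flags form a positive configuration, the moduli of the cluster variables satisfy the exchange relations. Positivity is invariant under the dihedral group \cite{FG1}, and the moduli do not depend on the orientation. Hence in (a) the same sequence of mutations serves for both orientations of the polygon.

\section{Gluing by symplectic reduction}\label{sec:glue}

\subsection{Products of operators}

Let $U$ be a real vector space with a skew form $\omega$ and a lattice. Let $Y\subset U$ be a subspace with a Haar measure, such that $Y\cap\ker\omega=0$. The space
\[
V(Y)=\{(u,u')\in U^2:u'-u\in Y\}\big/\{(u,u):u\perp Y\},
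\]
with the form $\omega(u',v')-\omega(u,v)$, is symplectic of dimension $2\dim Y$.

Embed $U$ in a symplectic space. A tempered distribution $a$ on $Y$ is then the \emph{symbol} of the operator $A=\int_Ya(y)W(y)dy$ from Schwartz to tempered vectors. Every element of the von Neumann algebra $W(Y)''$ has a symbol, and Schwartz symbols give elements of $W(Y)''$. The rule
\[W(u,u')A=W(u')AW(-u)\]
makes the space $L^2(Y)$ of symbols a model of $\cH(V(Y))$. In this way we regard operators as vectors.

Let $Y_1,\dots,Y_m\subset Y$ be spanned by sublattices whose sum spans $Y$. We normalize the measures by these sublattices and their sum. Put
\[\til U=\{(u_0,\dots,u_m)\in U^{m+1}:u_r-u_{r-1}\in Y_r\}.\]
It has maps $\iota_ru=(u_{r-1},u_r)\in V(Y_r)$ and $\partial u=(u_0,u_m)\in V(Y)$. The map $\iota=\bigoplus\iota_r$ and the map $\partial$ pull the symplectic forms back to the same form on $\til U$. Let $C=\iota\{u_0=u_m=0\}$. It is isomorphic to the kernel of the sum map $\bigoplus Y_r\to Y$, and we give it the lattice measure. Since
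\[\dim C=\sum\dim Y_r-\dim Y,\qquad \dim\iota\til U=\sum\dim Y_r+\dim Y,\]
we have $C^\perp=\iota\til U$ and $C^\perp/C=V(Y)$.

\begin{Lem}\label{layer}
(a) If the $A_r$ have Schwartz symbols on $Y_r$, then $\Red(A_1\ox\dots\ox A_m)\doteq A_m\cdots A_1$.

\noindent(b) Let $u\in\til U_\C$. If $A_r$ and $B_r=W(\iota_ru)A_r$ belong to $W(Y_r)''$ for all $r$, then
\[B_m\cdots B_1=W(\partial u)(A_m\cdots A_1).\]
\end{Lem}
\begin{proof}
(a) Multiplication of operators intertwines $W(\iota u)$ with $W(\partial u)$. On symbols, it is multiplication by a quadratic phase followed by integration over the fibres of $\bigoplus Y_r\to Y$. After conjugation by that phase, an element of $C$ acts as a translation along the fibres times the exponential of an affine function. Fibre integration is invariant under this action, so the exponential is $1$. Thus the map is $\Red$.

(b) The claim is clear for real $u$, so by \eqref{weyl} we may take $u=\bi w$. The hypothesis gives
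\[\langle B_rf,g\rangle=\langle A_rW(-\bi w_{r-1})f,\,W(\bi w_r)g\rangle\]
for all Gaussians $f,g$. Their span is a core for each of the self-adjoint operators $W(\pm\bi w_r)$. Therefore $A_rW(-\bi w_{r-1})\subset W(-\bi w_r)B_r$. Composing these inclusions gives the displayed identity for the two products. It is the desired equation of symbols tested on the Gaussians $y\mapsto\langle W(y)f,g\rangle$. This family is stable under real translations, so the test is sufficient.
\end{proof}

\subsection{Gluing of polyhedra}

Let $X$ be obtained from finitely many oriented balls $P$, whose boundaries are triangulated and marked, by gluing some triangles in pairs. The gluing maps reverse orientation and preserve the markings. We consider two cases:
\begin{enumerate}
\item[(B)] $X$ is a ball with all its vertices on $\partial X$.
\item[(M)] $X$ without its vertices is the interior of a compact 3-manifold $M$ with torus boundary components.
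\end{enumerate}
Restriction gives a map $\iota:U_X\to V=\bigoplus_PV_{\partial P}$. By Lemma \ref{kappa}, its kernel is spanned by the $\kappa_v(\mu)$ for the vertices $v$ of $X$. Let $C$ be the image of the vectors vanishing on $\partial X$. In case (B), $\iota$ is injective on these vectors, and $C$ gets the lattice measure. In case (M) we have $C=U_X/\ker\iota$ and use the quotient measure, with $\fh$ normalized by the root lattice.

\begin{Prop}\label{NZ}
The subspace $C$ is isotropic. In case (B), $C^\perp=\iota U_X$ and $C^\perp/C=V_{\partial X}$. In case (M), $C^\perp/C=H^1(\partial M;\fh)$, with the cup product as symplectic form up to a universal sign.
\end{Prop}
\begin{proof}
Glued triangles cancel, so $\iota$ pulls the form of $V$ back to that of $\partial X$. Let $X$ have $F$ triangles and $p$ balls. Counting variables gives
\[\dim\iota U_X=NF-np-n\chi(X).\]
In case (B) this equals $\half(\dim V+\dim V_{\partial X})$, and the claim follows. In case (M), $\chi(X)$ is the number $k$ of cusps, so $\dim C^\perp/C=2nk$.

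The corners $(f,v)$ of the triangles are the edges of a cell structure on $\partial M$. Let $\sigma$ be an $\fh$-valued 1-cocycle of the dual structure. We construct $u\in\bigoplus U_{\partial P}$ whose jump across each $f$ is $\sum_v\kappa_v(\sigma_{f,v})$. On the cycle of wedges around an edge $vw$, choose primitives $\phi_v,\phi_w$ of $\sigma$ at the two ends, and put $u_{vw}=\phi_v+\phi_w^*$. Then choose the interior coordinates freely on one side of each triangle. The result is unique modulo $U_X$.

Let $u,u'$ be two such vectors, and denote by a bar the average over the two sides of a triangle. Then
\[\omega(u,u')=\sum_{f,v}\big(\omega_f(\kappa_v(\sigma_{f,v}),\bar u')-\omega_f(\kappa_v(\sigma'_{f,v}),\bar u)\big).\]
For functions on a cycle of wedges put $I(\phi,\phi')=\sum_f(d\phi,\bar\phi')$. This is antisymmetric, and changes sign with the direction of the cycle. By \eqref{kap}, the end $v$ of an edge $vw$ contributes
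\[I(\phi_v,\phi_v')+\half\big(I(\phi_v,\phi_w'^{\,*})+I(\phi_w^*,\phi_v')\big).\]
The two ends see opposite directions, so the mixed terms cancel. By Stokes' formula, the remaining terms add up to $\pm\int_{\partial M}(\sigma\wedge\sigma')$.

Taking $\sigma'=0$ shows that $u\in C^\perp$. We obtain a map from cocycles to $C^\perp/C$ which pulls the form back to the cup product. The latter has rank $2nk$. So the map is onto, and its kernel consists of the coboundaries.
\end{proof}

We call the resulting map $\Red$ the \emph{gluing map} of $X$. Our measures are compatible with gluing some of the balls into a larger ball first. Hence gluing can be done in stages.

\begin{Lem}\label{simul}
Suppose that two triangulated polygons in $\bigsqcup\partial P$ are glued to each other. If their common marked triangulation is changed, and the intertwiners are applied on both sides, then the gluing map changes only by a phase.
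\end{Lem}
\begin{proof}
Consider one mutation, and let $e^\pm$ be the two copies of its basis vector. They are orthogonal, and $e^++e^-\in C$. The two sides have opposite forms, so $m_+$ on one side is the same linear map as $m_-$ on the other. This map preserves $C$, its measure and the identifications of Proposition \ref{NZ}, since it preserves the lattice and the $\kappa_v(\mu)$.

By \eqref{mutq}, the remaining factor is $F(\hat e^+,\hat e^-)$, where $F(x,y)=\Phi_{b\sqrt d}(x/\sqrt d)/\Phi_{b\sqrt d}(-y/\sqrt d)$. We can write $F=1+(x+y)F_1$, where the derivatives of $F_1$ grow at most polynomially. Finally, $\Red\circ(\hat e^++\hat e^-)=0$.
\end{proof}

\section{Tetrahedral symmetry and the 2--3 identity}\label{sec:tet}

\subsection{The flip operator}\label{sec:flip}

Take two marked triangulations of a polygon, and let $\Sigma$ be the sphere having them as lower and upper hemispheres. The lower hemisphere has the reversed orientation. Choose a sequence of mutations from the lower seed to the upper one, and identify all the spaces $U$ along the way by the linear maps in \eqref{mutq}. Then $V_\Sigma=V(U^0)$, and the quantum dilogarithms multiply to a unitary operator $K\in W(U^0)''$. We view $K$ as a vector in $\cS'(V_\Sigma)$.

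By \eqref{mutq}, intertwiners of the upper hemisphere act on operators by left multiplication. Those of the lower hemisphere act by right multiplication by the inverse. So $K$ is obtained from the identity operator either by mutating the upper hemisphere forwards, or by mutating the lower one backwards. By Theorem \ref{known}(b), the vector $K$ is independent, up to phase, of the sequence and of which hemisphere is called upper. It transforms by the intertwiners when the markings change.

An oriented tetrahedron $\Delta$ with marked faces and a flat angle structure $\theta^0$ gives such a sphere. The polygon is a quadrilateral, and its two diagonals are the edges with angle $\pi$. We denote the resulting \emph{flip operator} by
\[\Psi_\Delta(\theta^0)\in\cS'(V_{\partial\Delta}).\]

To write it down, number the vertices $0,1,2,3$ in cyclic order, with lower diagonal $02$. In the \emph{standard marking}, the faces containing $01$ have base $01$ and word $(i_1,\dots,i_N)$. The faces containing $23$ have base $23$ and word $(j_1^*,\dots,j_N^*)$. Let $B_k$ and $B'_l$ be the two chains of flags, and put $h_{kl}=h(B_k,B_l')$, $c=u_{01}$ and $c'=u_{23}$. Let $\til U$ be the space of all data $(h_{kl},c,c')$, $0\le k,l\le N$, with
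\[h_{kl}-h_{k-1,l}\in\R\alpha_{i_k},\qquad h_{kl}-h_{k,l-1}\in\R\alpha_{j_l}.\]
The four sides of the grid give the four faces of $\Delta$. Its corners are $h_{00}=u_{02}$, $h_{N0}=u_{12}$, $h_{0N}=u_{03}$ and $h_{NN}=u_{13}$.

The flip is realized as follows \cite{FZ,GS}. Each staircase path from $(N,0)$ to $(0,N)$ gives a seed. Pushing the path across the square with corners $(k-1,l-1)$ and $(k,l)$ does nothing if $i_k\ne j_l$. If $i_k=j_l=i$, it is a mutation with exchange relation $e^\eta=1+e^\xi$, where
\begin{equation}\label{xieta}
\xi=c_k+c_l'-\half(\alpha_i,h_{k-1,l}+h_{k,l-1}),\qquad
\eta\,\alpha_i^\vee=h_{k-1,l-1}+h_{kl}-h_{k-1,l}-h_{k,l-1}.
\end{equation}
Number these squares $r=1,\dots,m$ in the order of mutation, and write $\xi_r,\eta_r,d_r,b_r$ for their data. The maps $m_+$ correspond to setting all $\eta_r=0$. Under them, the basis vector mutated at the square $(k,l)$ becomes the vector $\gamma_r$ with $c=c'=0$ and
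\[h_{k'l'}=(1-1_{k'\ge k}-1_{l'\ge l})\,\alpha_i .\]
These vectors generate the lattice of $U^0$. We are therefore in the setting of Lemma \ref{layer}, with $Y_r=\R\gamma_r$ and the above $\til U$, and
\begin{equation}\label{flip}
\Psi_\Delta(\theta^0)=\varphi_m(\hat\gamma_m)\cdots\varphi_1(\hat\gamma_1),\qquad\varphi_r(z)=\Phi_{b_r}(z/\sqrt{d_r}).
\end{equation}
We have $\xi_r=\omega(u_{r-1},\gamma_r)$ and $u_r=u_{r-1}-\eta_r\gamma_r/d_r$. So $V(Y_r)$ is the plane with coordinates $(\xi_r,\eta_r)$ and form $\eta_r\wedge\xi_r/d_r$. It acts on functions of $z=\hat\gamma_r$ by
\begin{equation}\label{model}
W(\xi,\eta)F(z)=e^{-2\pi\bi\eta(z+\xi/2)/d_r}F(z+\xi).
\end{equation}
By the behaviour of $\Phi_b$ at infinity, $W(\xi,\eta)\varphi_r$ is a Schwartz function when
\begin{equation}\label{triangle}
0<\im\eta<\im\xi<(1+b_r^2)/2b.
\end{equation}

Define two linear maps $U_{\partial\Delta}\to\fh$ by
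\[\ell_1(u)=u_{01}+u_{23}-u_{03}-u_{12},\qquad\ell_2(u)=u_{02}+u_{13}-u_{03}-u_{12}.\]

\begin{Lem}\label{tele}
There are real numbers $x_r>0$ and $y_r$ such that, on $\til U$,
\[(\rho_b,\ell_1)=\sum_r(x_r\xi_r+y_r\eta_r)/d_r,\qquad(\rho_b,\ell_2)=\sum_r(1+b_r^2)\eta_r/d_r .\]
\end{Lem}
\begin{proof}
The alternating sum in \eqref{xieta} vanishes on squares with $i_k\ne j_l$. Adding it over all squares gives $\ell_2$. This proves the second identity.

For the first we may restrict to the subspace where all $\eta_r$ vanish. There $h_{kl}=h_k+h_l'$, and $\xi_r=p_k+p_l'$, where $p$ and $p'$ are formed from $(h,c)$ and $(h',c'^{\,*})$ with the words $(i_k)$ and $(j_l)$. By \eqref{psum},
\[(\rho_b,\ell_1)=\sum_k(\rho_b,\beta_k^\vee)p_k+\sum_l(\rho_b,\beta_l'^{\,\vee})p_l'.\]
Applying the reflections to $\rho_b$ one at a time gives $\sum_k(\rho_b,\beta_k^\vee)\alpha_{i_k}=2\rho_b$. Hence $S_i=\sum_{i_k=i}(\rho_b,\beta_k^\vee)$ is the same for both words. So we can take $x_r=d_r(\rho_b,\beta_k^\vee)(\rho_b,\beta_l'^{\,\vee})/S_i>0$.
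\end{proof}

\subsection{Tetrahedral symmetry}

Let $\delta$ be a difference of two angle structures. It has sum zero at each vertex, so there is a unique $w(\delta)\in V_{\partial\Delta}$ with
\begin{equation}\label{shift}
\omega(w(\delta),u)=\frac1{2\pi b}\sum_{\text{edges }e}\delta_e\,(\rho_b,u_e).
\end{equation}
For the flat structure $\theta^0$ of \eqref{flip}, this reads
\begin{equation}\label{shift2}
2\pi b\,\omega(w(\theta-\theta^0),\cdot)=\big(\rho_b,\ \theta_{01}\ell_1-(\pi-\theta_{02})\ell_2\big).
\end{equation}

\begin{Thm}\label{sym}
For every angle structure $\theta$, the vector
\[\Psi_\Delta(\theta):=W\big(\bi w(\theta-\theta^0)\big)\Psi_\Delta(\theta^0)\]
is tempered. Up to phase, it does not depend on the flat structure $\theta^0$, and it transforms by the intertwiners when the markings change. It is a Schwartz vector if $\theta$ is positive. In that case, in the standard marking, $w(\theta-\theta^0)$ is an interior point of $\cK(\Psi_\Delta(\theta^0))$.
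\end{Thm}
\begin{proof}
A change of marking uses only mutations interior to a face. Their basis vectors are orthogonal to $w(\delta)$, and their linear maps preserve the edge values. By Lemma \ref{tube}(c), we may therefore work in any convenient marking.

\emph{Step 1: one positive structure.} Use the standard marking, and take $\theta_{02}=\pi/2$ and $\theta_{01}=\epsilon$. Define $\til w\in\bigoplus V(Y_r)$ by
\[2\pi b\,(\xi_r,\eta_r)=\big(\tfrac\pi2(1+b_r^2)-\epsilon y_r,\ \epsilon x_r\big).\]
By Lemma \ref{tele} and \eqref{shift2}, $\til w$ lies in $C^\perp$ and projects to $w(\theta-\theta^0)$. For small $\epsilon>0$, all components of $\bi\til w$ satisfy \eqref{triangle}. Lemma \ref{layer} then gives
\begin{equation}\label{step1}
W\big(\bi w(\theta-\theta^0)\big)\Psi_\Delta(\theta^0)\doteq\Red\Big(W(\bi\til w)\bigotimes_r\varphi_r\Big)\in\cS(V_{\partial\Delta}).
\end{equation}
The same argument applies to all points of $C^\perp$ near $\til w$. So $w(\theta-\theta^0)$ is interior to $\cK(\Psi_\Delta(\theta^0))$.

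\emph{Step 2: comparison of two flips.} Let $\theta^1$ have angle $\pi$ on $03$ and $12$. Its quadrilateral has the cyclic order $(1,0,2,3)$ and lower diagonal $03$. Thus $\Psi_\Delta(\theta^1)$ is given by the same grid, reflected in the index $k$ and traversed backwards. The space $\til U$, the map $\partial$ and the lattice of vectors vanishing on $\partial\Delta$ are unchanged.

The reflection replaces $(\xi,\eta)$ in \eqref{xieta} by $(\xi-\eta,-\eta)$. Running a mutation backwards inverts its dilogarithm and changes the sign of the second coordinate. So the square $r$ now carries the function $\varphi_r^{-1}$, on which $(\xi,\eta)$ acts by the operator $W(\xi-\eta,\eta)$ of \eqref{model}.

Suppose first that $d_r=1$. On symbols, that is, on Fourier transforms, \eqref{model} becomes
\[W(\xi,\eta)f(t)=e^{2\pi\bi\xi(t+\eta/2)}f(t+\eta).\]
Hence $e^{-\pi\bi t^2}W(\xi-\eta,\eta)e^{\pi\bi t^2}=W(\xi,\eta)$, and multiplication by $e^{-\pi\bi t^2}$ identifies the new model with the old one. By \eqref{FT}, it takes the symbol of $\varphi_r^{-1}$ to $e^{-\pi Qt}$ times that of $\varphi_r$, which is the symbol of $W(\bi Q/2,0)\varphi_r$. Rescaling $z,\xi,\eta$ by $\sqrt{d_r}$, we find in general that $\varphi_r^{-1}$ corresponds to $W(\bi(1+b_r^2)/2b,0)\varphi_r$.

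Let $\til w^1$ have the components $((1+b_r^2)/2b,0)$. By Lemma \ref{tele} and \eqref{shift2}, it lies in $C^\perp$ and projects to $w(\theta^1-\theta^0)$. Apply Lemma \ref{layer} to the second factorization, with the translation $\bi(\til w-\til w^1)$. By \eqref{red}, the two reductions agree up to phase. So $W(\bi w(\theta-\theta^1))\Psi_\Delta(\theta^1)$ also equals the right side of \eqref{step1}, up to phase. Therefore
\[\Psi_\Delta(\theta^1)\doteq W\big(\bi w(\theta^1-\theta^0)\big)\Psi_\Delta(\theta^0).\]

\emph{Step 3.} Even permutations of the vertices permute the flat structures cyclically, so Step 2 applies to every pair of them. The convex set $\cK(\Psi_\Delta(\theta^0))$ thus contains the closed triangle of all $w(\theta-\theta^0)$. By Step 1, one point of this triangle is interior to $\cK(\Psi_\Delta(\theta^0))$. Hence so is every point of the open triangle, and Lemma \ref{tube}(b) applies.
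\end{proof}

\subsection{The 2--3 identity}

For a complex $X$ of tetrahedra with positive angle structures, put
\begin{equation}\label{PsiX}
\Psi_X(\theta)=\Red\bigotimes_\Delta\Psi_\Delta(\theta).
\end{equation}

\begin{Thm}\label{pent}
(a) Let $X'$ and $X''$ be the triangulations of an oriented bipyramid with three and with two tetrahedra, with the same marked boundary. Suppose that they carry positive angle structures with the same total angle at each boundary edge, and with total angle $2\pi$ at the interior edge of $X'$. Then $\Psi_{X'}\doteq\Psi_{X''}$.

\noindent(b) Let $X'$ and $X''$ be the two triangulations of a pyramid over a quadrilateral. Suppose that they carry positive angle structures with the same total angle at each edge of the pyramid, and with total angle $\pi$ at the diagonals of the base. Then the intertwiner of the flip of the base takes $\Psi_{X'}$ to $\Psi_{X''}$, up to phase.
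\end{Thm}
\begin{proof}
In the pentagon $01234$ one passes from the diagonals $\{13,14\}$ to $\{02,03\}$ in two ways: by flips in $1234$, $0124$, $0234$, or by flips in $0134$, $0123$. Stacking the corresponding flat tetrahedra gives the two triangulations of the bipyramid. By Theorem \ref{sym}, we may use these flat structures $\theta^0$ to define all five vectors $\Psi_\Delta(\theta)$.

Consider either sequence, and let $Y_r$ be spanned by the variables interior to the $r$-th quadrilateral. A mutation at $e$ changes the basis vectors only by multiples of $e$, and every variable not on a side is interior to one of the quadrilaterals. So the lattices of the $Y_r$ generate that of $U^0$. Moreover $\til U=U_X$ and $V(Y_r)=V_{\partial\Delta_r}$. Hence the reduction of Lemma \ref{layer} is the gluing map.

Let $w=(w(\theta-\theta^0))_r$. By \eqref{shift}, its pairing with $\iota u$ is $(2\pi b)^{-1}\sum_e\delta_e(\rho_b,u_e)$, where $\delta_e$ is the total of $\theta-\theta^0$ around $e$. At the interior edge both totals are $2\pi$. So $w\in C^\perp$, and its image $w_\partial\in V_{\partial X}$ is the same for both sequences. Lemma \ref{layer} gives
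\[\Psi_X(\theta)\doteq W(\bi w_\partial)K,\]
where $K$ is the product of the flips. By Section \ref{sec:flip}, the vector $K$ is the same for both sequences, up to phase. This proves (a).

For (b), take $0$ as the apex, and let the tetrahedron $1234$ keep its flat angles. Lemma \ref{layer}(b) still applies, since its flip $K_1$ is unitary. We obtain $B_3B_2K_1\doteq\Psi_{X''}$, where $B_2$ and $B_3$ are the operators of $0124$ and $0234$. By Lemma \ref{layer}(a), $B_3B_2\doteq\Psi_{X'}$. Right multiplication by $K_1$ is the intertwiner of the base.
\end{proof}

This completes the proof of part (1) of the Main Theorem.

\section{Invariants of 3-manifolds and links}\label{sec:inv}

Let $\cT$ be an ideal triangulation of an oriented 3-manifold $M$ with torus boundary components. Let $\theta$ be a positive angle structure with total angle $2\pi$ at every edge. Formula \eqref{PsiX} defines a \emph{partition function}
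\[Z_b(\cT,\theta)\in\cS(H^1(\partial M;\fh)).\]
Theorems \ref{sym} and \ref{pent}, together with Lemma \ref{simul}, give the following.

\begin{Cor}
Up to phase, $Z_b(\cT,\theta)$ does not depend on the markings, and it is unchanged by 2--3 moves as in Theorem \ref{pent}(a).
\end{Cor}

To treat every hyperbolic manifold, we pass to polyhedra. Let $P$ be a convex ideal polyhedron, drawn in the Klein model. A triangulation of $P$ without new vertices is \emph{regular} if its tetrahedra are the domains of linearity of a convex piecewise linear function. Regular triangulations exist, and any two are connected through regular ones by modifications along circuits \cite[Chapter 7]{GKZ}. With the hyperbolic dihedral angles, each of them defines a vector $\Psi_P\in\cS(V_{\partial P})$ by \eqref{PsiX}.

\begin{Prop}\label{poly}
The vectors $\Psi_P$ of any two marked regular triangulations correspond, up to phase, under the intertwiners of the faces of $P$.
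\end{Prop}
\begin{proof}
The vertices lie on a sphere. So a circuit consists either of the five vertices of a convex bipyramid or of the four vertices of a planar convex quadrilateral. In the first case the modification is a 2--3 move, and Theorem \ref{pent}(a) applies.

In the second case the modification retriangulates the pyramids over the quadrilateral. If the quadrilateral lies in $\partial P$, there is one pyramid, and Theorem \ref{pent}(b) applies. The intertwiner commutes with gluing on the other tetrahedra, by \eqref{red}, since its mutations are interior to a face that is not glued. Otherwise there are two pyramids, and the two intertwiners cancel by Lemma \ref{simul}. By Theorem \ref{known}(b), the total intertwiner on each face depends only on its initial and final marked triangulations.
\end{proof}

Thus $\Psi_P$ is defined, up to phase, for every marked triangulation of the faces of $P$.

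\begin{Def}\label{defZ}
Let $M$ be an oriented cusped hyperbolic 3-manifold of finite volume. Take its Epstein--Penner decomposition \cite{EP} into convex ideal polyhedra $P$, for cusp neighbourhoods of equal volume. Choose a marked triangulation of each 2-cell, and put
\[Z_b(M)=\Red\bigotimes_P\Psi_P\ \in\ \cS(H^1(\partial M;\fh)).\]
\end{Def}

\begin{Thm}\label{inv}
Up to phase, $Z_b(M)$ depends only on the oriented topological manifold $M$.
\end{Thm}
\begin{proof}
The choices inside the polyhedra do not matter by Proposition \ref{poly}, and those on the 2-cells do not matter by Lemma \ref{simul}. The decomposition is determined by the hyperbolic metric, which is unique by Mostow--Prasad rigidity.
\end{proof}

Let $M$ be the complement of an oriented hyperbolic link $L$ with $k$ components. Evaluation on the meridians and the preferred longitudes gives $H^1(\partial M;\fh)=\fh^k\oplus\fh^k$. Take the model $L^2(\fh^k)$ in which the first summand acts by translations and the second by characters. We define $J_b(L;\lambda_1,\dots,\lambda_k)$ to be $Z_b(M)$ in this model.

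\begin{Rem}
The variable $2\pi b\lambda_j$ is the logarithm of the meridian holonomy. This is the parameter that labels a positive representation in its cluster realization \cite{SS,Ip4,GS}. Changing the framing of the $j$-th component by one multiplies $J_b$ by $e^{\pm\pi\bi(\lambda_j,\lambda_j)}$. For $\fsl_2$ and $\lambda_j=\lambda\alpha$ this agrees, up to a constant phase, with $v^{\pm1}$, where $v=e^{2\pi\bi(\lambda^2+Q^2/4)}$ is the ribbon element of \cite{Ip3}.
\end{Rem}

\section{The volume conjecture}\label{sec:vol}

In this section $b$ is small, and $\HH$ is the upper half plane.

\subsection{Semiclassical families}

\begin{Def}
A family $\psi_b\in\cS(V)$ has \emph{center} $a\in V$ and \emph{weight} $s\in\R$ if, after multiplication by suitable phases,
\[e^{s/2\pi b^2}\,W(a/2\pi b)\,\psi_b\]
converges in $\cS(V)$ to a Gaussian or to zero as $b\to0$. In the first case the family is \emph{nondegenerate}.
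\end{Def}

Put $y=2\pi bz$. By \eqref{semi} and \eqref{model},
\begin{equation}\label{one}
W\Big(\frac{\xi}{2\pi b},\frac{\eta}{2\pi b}\Big)\varphi_r(z)=\exp\Big(\frac{\Li(-e^{\xi+y})+\eta(y+\xi/2)}{2\pi\bi b_r^2}+b_r^2\varepsilon_{b_r}(\xi+y)\Big).
\end{equation}
We will use the functions
\begin{align*}
S_\xi(y)&=\Li(-e^{\xi+y})-\Li(-e^\xi)+y\log(1+e^\xi),\\
\Lambda(X)&=\Li(-X)+\half\log X\log(1+X).
\end{align*}
The function $S_\xi$ vanishes to second order at $0$. Its second derivative $-e^{\xi+y}/(1+e^{\xi+y})$ is bounded on $\R$, with all its derivatives, when $|\im\xi|<\pi$. So $S_\xi(2\pi bz)/b^2$ is smooth in $(b,z)$ up to $b=0$, with derivatives of polynomial growth in $z$.

\begin{Lem}\label{calc}
(a) Under tensor products, centers form direct sums and weights add.

\noindent(b) If the center lies in $C^\perp$, reduction preserves the weight and projects the center to $C^\perp/C$.

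\noindent(c) The intertwiner of a mutation preserves the weight and moves the center by \eqref{mutcl}.

In each case the result is nondegenerate if and only if all the inputs are.
\end{Lem}
\begin{proof}
Part (a) is clear, and (b) follows from \eqref{red}. For (c), let $\xi=\omega(a,e)$ and $\eta=\log(1+e^\xi)$. After translating the two centers to the origin, the dilogarithm in \eqref{mutq} becomes the function \eqref{one} of $z=\hat e$. Up to phase it equals $\exp(S_\xi(y)/2\pi\bi b_r^2+b_r^2\varepsilon_{b_r})$. It has modulus one, its derivatives grow polynomially uniformly in $b$, and it converges with all derivatives, locally uniformly, to $e^{\bi cz^2}$ with $c$ real. So it converges as an operator on convergent families in $\cS(V)$. The limit is unitary and preserves Gaussians.
\end{proof}

\begin{Lem}\label{local}
Let $X\in\HH$ and $(\xi,\eta)=(\log X,\log(1+X))+b^2(\xi',\eta')$. Then \eqref{one} is the product of $e^{\Lambda(X)/2\pi\bi b_r^2}$ and a function with an asymptotic expansion in $\cS(\R)$ in powers of $b$, whose leading term is a centered Gaussian. The expansion is locally uniform in $(X,\xi',\eta')\in\HH\times\C^2$.
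\end{Lem}
\begin{proof}
After removing $\Lambda(X)/2\pi\bi b_r^2$, the exponent is the sum of four terms: a constant, smooth in $b$; a linear term $O(b)z$; the term $b_r^2\varepsilon_{b_r}$; and $S_\xi(y)/2\pi\bi b_r^2$. Since $0<\im\xi<\pi$, we have $\im S_\xi''<0$ on $\R$. Hence $\im S_\xi(y)\le-c\min(y^2,|y|)$, and the function is $O(e^{-c'|z|})$ uniformly for small $b$. Derivatives in $b$ and $z$ of the smooth terms only produce factors of polynomial growth. So Taylor's formula in $b$, together with the expansion of $\varepsilon_{b_r}$, gives the claim.
\end{proof}

The next lemma spreads an asymptotic expansion from a small disc, using only a polynomial bound elsewhere.

\begin{Lem}\label{spread}
Let $F_b:\HH\to\cS(V)$, $0<b\le b_0$, be holomorphic. Suppose that, for some $k$, we have $\|F_b(x)\|_{-k}=O(b^{-k})$ locally uniformly in $x$. Suppose also that, on some disc, $F_b$ is bounded in $\cS(V)$ and has a uniform asymptotic expansion in $\cS(V)$ in powers of $b$. Then $F_b$ converges in $\cS(V)$, locally uniformly on $\HH$.
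\end{Lem}
\begin{proof}
Fix a compact set $E\subset\HH$ and an integer $p>0$. Let $G_b$ be a holomorphic family satisfying the first hypothesis, and suppose that $\|G_b\|_m=O(b^j)$ on the disc. Consider a Hermite coefficient of $G_b$, and let $\epsilon^{-1}\ge1$ be its weight in the norm $\|\cdot\|_1$. By the two-constants theorem, on $E$ this coefficient is at most
\[C\,(b^j\epsilon^{m})^{t}(b^{-k}\epsilon^{-k})^{1-t},\]
where $t\in(0,1)$ depends only on $E$ and the disc, and $C$ does not depend on $b$ or on the coefficient. Taking $G_b=F_b$, $j=0$ and $m$ large gives $\|F_b\|_p=O(b^{-k})$ on $E$.

Now let $(TF)_b=F_{b/2}$, and take
\[G=(T-1)(T-2^{-1})\cdots(T-2^{1-m})F .\]
This operator kills the first $m$ terms of the expansion, so we may take $j=m$. For large $m$ we get $\|G_b\|_p=O(b^{1/2})$ on $E$.

Suppose that $(T-2^{-l})H=O(b^{1/2})$ with $l\ge1$, and that $H_b$ is bounded for $b\in[b_0/2,b_0]$. Iterating $H_{b/2}=2^{-l}H_b+O(b^{1/2})$ shows that $H=O(b^{1/2})$. Removing the factors one at a time, we obtain $\|F_{b/2}-F_b\|_p=O(b^{1/2})$ on $E$. Hence $\|F_b\|_p$ is bounded on $E$. As $p$ and $E$ are arbitrary, Vitali's theorem completes the proof.
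\end{proof}

\subsection{Asymptotics of one tetrahedron}

Let $\phi:SL_2\to G$ be a principal homomorphism which respects the standard Borel subgroups, Cartan subgroups, and split and compact real forms. A nonzero vector $\bv=g\binom10\in\C^2$ determines the decorated flag represented by $\phi(g)$. Up to phase, $\bv$ is the same thing as a horoball in hyperbolic space.

So a marked ideal triangle $f$ with horoballs at its vertices has a \emph{principal point} $a_f\in U_f$, which is invariant under orientation preserving isometries. Its edge values are $2l_{vw}\rho^\vee$, where $l_{vw}=\log|\det(\bv_v,\bv_w)|$. All ideal triangles are congruent, so
\begin{equation}\label{princ}
a_f=a_f^0+\sum_v\kappa_v(2t_v\rho^\vee),\qquad t_v+t_w=l_{vw},
\end{equation}
where $a_f^0$ depends only on the marking and has zero edge values.

Points in cyclic order on a circle give a positive configuration of flags \cite{FG1}. Hence the principal points of the different marked triangulations of a planar ideal polygon are related by the maps \eqref{mutcl}.

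\begin{Thm}\label{tetasym}
Let $\Delta$ be an ideal hyperbolic tetrahedron with dihedral angles $\theta$ and any markings. Then $\Psi_\Delta(\theta)$ is a nondegenerate family of weight $D\Vol(\Delta)$, whose center is the principal point $a_\Delta\in V_{\partial\Delta}$.
\end{Thm}
\begin{proof}
By Lemma \ref{calc}(c) we may use the standard marking. We fix the phase of $\Psi_\Delta(\theta^0)$ by \eqref{flip}.

\emph{Step 1: a holomorphic family.} Given numbers $l_e$ on the six edges and $\mu=\mu^*\in\fh$, consider the vector whose restriction to each face is $\sum_v\kappa_v(2t_v\mu)$, with $t_v$ as in \eqref{princ}. Put
\[\xi=l_{01}+l_{23}-l_{03}-l_{12},\qquad\eta=l_{02}+l_{13}-l_{03}-l_{12}.\]
Adding \eqref{kap} over the four faces shows that the class $\nu_\mu(\xi,\eta)\in V_{\partial\Delta}$ of this vector satisfies
\begin{equation}\label{nu}
\omega(\nu_\mu(\xi,\eta),u)=\big(\mu,\ \eta\,\ell_1(u)-\xi\,\ell_2(u)\big).
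\end{equation}
In particular, with $a^0=(a^0_f)$,
\begin{equation}\label{nu2}
\omega(\nu_\mu(\xi,\eta),a^0)=0,\qquad\omega(\nu_\mu(\xi,\eta),\nu_\mu(\xi',\eta'))=2(\mu,\mu)(\eta\xi'-\xi\eta').
\end{equation}

From now on let $x\in\HH$, $\xi=\log x$ and $\eta=\log(1+x)$. Let $\Delta(x)$ be the ideal tetrahedron whose angles $\theta(x)$ are given by $\theta_{01}=\im\eta$ and $\theta_{02}=\pi-\im\xi$. Every ideal tetrahedron is of this form. Its volume is
\[\Vol(x)=-\im\Li(-x)-\re\xi\,\im\eta ,\]
which is bounded and tends to $0$ as $x\to\R\cup\{\infty\}$. Put
\[a_b(x)=a^0+\nu_{\rho_b}(\xi,\eta).\]
The moduli of the cross-ratios of the vertices are $|x|$ and $|1+x|$, so $\re a_0(x)=a_{\Delta(x)}$. By \eqref{shift2} and \eqref{nu}, $\im a_b(x)=2\pi b\,w(\theta(x)-\theta^0)$. Define
\[F_b(x)=e^{-D_b\Lambda(x)/2\pi\bi b^2}\ W\big(a_b(x)/2\pi b\big)\,\Psi_\Delta(\theta^0).\]
By Theorem \ref{sym} and Lemma \ref{tube}(b), this is a holomorphic map $\HH\to\cS(V_{\partial\Delta})$. Using $W(u+\bi w)=e^{\pi\omega(u,w)}W(u)W(\bi w)$ and \eqref{nu2}, we find
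\begin{equation}\label{Fb}
F_b(x)\doteq e^{D_b\Vol(x)/2\pi b^2}\ W\big(\re a_b(x)/2\pi b\big)\,\Psi_\Delta(\theta(x)).
\end{equation}
Now $(D_b-D)/b^2$ converges and $a_b-a_0=O(b^2)$. So it remains to prove that $F_b(x)$ converges to a Gaussian for every $x\in\HH$.

\emph{Step 2: the maximum principle.} Each of the three flips is obtained from a fixed tempered vector by a fixed sequence of intertwiners. By the bounds on the derivatives of $\Phi_b$, its norm $\|\cdot\|_{-k}$ is $O(b^{-k})$ for some $k$. We have $w(\delta)=O(b^{-1})$. So Lemma \ref{tube}(a) gives the same bound, with a larger $k$, for $\Psi_\Delta(\theta)$ uniformly in $\theta$.

Put $P(x)=(\bi+\xi)(\bi+\eta)$. This function is holomorphic on $\HH$, and $|P|\ge\max(1,|\re\xi|,|\re\eta|)$. By \eqref{Fb}, after increasing $k$ again, there is $j$ such that
\[\|P(x)^{-j}F_b(x)\|_{-k}\le Cb^{-k}e^{D_b\Vol(x)/2\pi b^2},\]
with $C$ independent of $x$ and $b$. For fixed $b$, the right side tends to $Cb^{-k}$ at every point of $\R\cup\{\infty\}$. The maximum principle therefore removes the exponential:
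\begin{equation}\label{bound}
\|F_b(x)\|_{-k}\le Cb^{-k}|P(x)|^j,\qquad x\in\HH .
\end{equation}

\emph{Step 3: an expansion near $x=0$.} For real $x>0$, take four points in cyclic order on a circle with this cross-ratio. All variables on the grid satisfy the exchange relations. They give a point $\til a(x)\in C^\perp\subset\bigoplus V(Y_r)$ which projects to $a_0(x)$ and has components $(\log X_r,\log(1+X_r))$. From $u_r=u_{r-1}-\eta_r\gamma_r/d_r$ we get
\[X_r=e^{\omega(u_0,\gamma_r)}\prod_{s<r}(1+X_s)^{-\omega(\gamma_s,\gamma_r)/d_s}.\]
The only nonzero edge value of $\gamma_r$ on the lower hemisphere is a simple root, on the edge $02$. So \eqref{nu} gives $\omega(u_0,\gamma_r)=\log x+\mathrm{const}$. By induction on $r$, the function $X_r/x$ is holomorphic near $x=0$ and positive at $0$.

Hence $\til a(x)$ continues analytically to a small closed disc centered on the positive imaginary axis, on which all $X_r$ lie in $\HH$. There it still belongs to $C^\perp_\C$ and projects to $a_0(x)$. The projection preserves the forms, so $\omega(\til a,d\til a)=\omega(a_0,da_0)$. Since $2\,d\Lambda=\xi\,d\eta-\eta\,d\xi$, this and \eqref{nu2} give
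\begin{equation}\label{dilog}
\sum_r\Lambda(X_r)/d_r=D\,\Lambda(x).
\end{equation}
The constant of integration is zero because both sides vanish as $x\to0$.

Lift $a_b-a_0=b^2\nu_\rho(\xi,\eta)$ to $C^\perp_\C$ by a fixed linear section, and add the lift to $\til a$. For small $b$, the sum divided by $2\pi b$ satisfies \eqref{triangle} on the disc. By Lemma \ref{layer}, $W(a_b/2\pi b)\Psi_\Delta(\theta^0)$ is then the image of a tensor product of functions \eqref{one} under a reduction that does not depend on $b$. By Lemma \ref{local} and \eqref{dilog}, $F_b$ has a uniform asymptotic expansion on the disc, whose leading term is a centered Gaussian.

\emph{Step 4: the limit.} By \eqref{bound}, Step 3 and Lemma \ref{spread}, $F_b$ converges on all of $\HH$ to a holomorphic map $F_0:\HH\to\cS(V_{\partial\Delta})$. On the disc,
\[F_0(x)(y)=c(x)e^{-y\cdot A(x)y}.\]
The functions $c$ and $cA$ are given by the value and the Hessian of $F_0(x)$ at $y=0$. So $c$ extends holomorphically and $A$ meromorphically to $\HH$, and the formula holds wherever $c\ne0$. A pole of $A$ would give $F_0(x)(y)$ an essential singularity for some $y$. So $A$ is holomorphic, and the formula holds everywhere.

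If $c(x)\ne0$, then $\re A(x)>0$ because $F_0(x)$ is a Schwartz function. Thus $\Psi_\Delta(\theta(x))$ always has the asserted center and weight, and it is nondegenerate for $x$ outside a discrete subset of $\HH$.

\emph{Step 5: no exceptions.} Given $\Delta$, choose a fifth ideal point so that the five points span a convex bipyramid, with $\Delta$ as one of its two halves. The possible choices form a nonempty open set. Each tetrahedron of the other triangulation has the fifth point as a vertex, so its shape depends injectively on that point. For a generic choice, these three tetrahedra are therefore nondegenerate.

Choose horoballs at the five points. For either triangulation $X$, the principal points form an element of $U_X$, whose image lies in $C^\perp$ by Proposition \ref{NZ}. By Lemma \ref{calc}, the two sides of Theorem \ref{pent}(a) have the same center and the same weight, and the side with three tetrahedra is nondegenerate. So the other side is nondegenerate, and hence so is $\Psi_\Delta(\theta)$.
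\end{proof}

\subsection{Proof of the Main Theorem}

Only part (3) remains. Choose cusp neighbourhoods of $M$. They give horoballs at the vertices of every polyhedron $P$ in Definition \ref{defZ}.

Take a regular triangulation $X$ of $P$. The principal points of its triangles form an element of $U_X$. By Theorem \ref{tetasym} and Lemma \ref{calc}(a),(b), the family $\Psi_P$ is nondegenerate, has weight $D\Vol(P)$, and is centered at the principal point of $\partial P$. The faces of $P$ are planar. So by Lemma \ref{calc}(c), the same holds after we pass to the marked triangulations chosen on the 2-cells of $M$.

The gluing maps are isometries preserving the horoballs. Hence the principal points of the polyhedra agree on glued triangles, and the center of $\bigotimes_P\Psi_P$ lies in $C$. By Lemma \ref{calc}(b), $Z_b(M)$ is a nondegenerate family with center $0$ and weight
\[\sum_PD\Vol(P)=D\Vol(M).\]
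This is part (3). A Gaussian vanishes nowhere, so for a hyperbolic link $e^{D\Vol(S^3\setminus L)/2\pi b^2}|J_b(L;\lambda)|$ has a finite positive limit for every $\lambda$. This proves \eqref{VC}.\qed

\begin{Rem}
The same proof gives the asymptotics of $Z_b(\cT,\theta)$ for any geometric triangulation with its hyperbolic angles. For an arbitrary positive angle structure, Theorem \ref{tetasym} and \eqref{red} give
\[\|Z_b(\cT,\theta)\|=O\big(e^{-D\Vol(\theta)/2\pi b^2}\big),\]
where $\Vol(\theta)$ is the sum of the volumes of the ideal tetrahedra with these angles. Indeed, a real translation of $\psi$ does not change $|\langle W(c)\psi,\psi\rangle|$.
\end{Rem}

\end{document}
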